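\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{\indent\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\indent\sc Lemma}
\newtheorem{proposition}[theorem]{\indent\sc Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{\indent\sc Remark}
\newtheorem{example}[theorem]{\indent\sc Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title[Neighborhoods of a cycle of rational curves]
{Optimal arithmetic conditions for neighborhoods of a cycle of rational curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

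\begin{abstract}
Koike proved that a cycle of rational curves in a complex surface has a standard neighborhood if the monodromy $t\in{\rm U}(1)$ of its normal bundle is Diophantine. We prove that, in every compact surface and for every $t\in{\rm U}(1)$ of infinite order, the neighborhood is standard if and only if $\inf_m|t^m-1|^{1/m}>0$. This is weaker than Brjuno's condition. In arbitrary surfaces, we classify the neighborhoods of cycles on which no compact curves accumulate, under P\'erez-Marco's condition, and we show that this condition is optimal.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a non-singular complex surface and $C\subset S$ a cycle of $n\geq1$ rational curves (for $n=1$, a rational curve with one node). Suppose that $N:=[C]|_C$ has degree zero on each component. Once the cycle is oriented, $N$ is determined by its monodromy $t\in\C^*$. We study the case where
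\[
t=e^{2\pi i\theta},\qquad \theta\in\mathbb{R}\setminus\mathbb{Q}.
\]
For Diophantine $\theta$, Koike \cite[Theorem 1.1]{K2} proved that the germ $(S,C)$ is {\it standard}, that is, isomorphic to the model $V_t(0)$ of Example \ref{ex:model}.

Let $m_k$ be the denominators of the convergents of $\theta$. We use three conditions:
\begin{itemize}
\item[(B)] $\sum_k m_k^{-1}\log m_{k+1}<\infty$ (Brjuno);
\item[(E)] $\inf_{m\geq1}|t^m-1|^{1/m}>0$, or equivalently $\sup_k m_k^{-1}\log m_{k+1}<\infty$;
\item[(P)] $\sum_{k\geq1} m_k^{-1}\log\log m_{k+1}<\infty$ (P\'erez-Marco).
\end{itemize}
We have Diophantine $\Rightarrow$ (B) $\Rightarrow$ (E) $\Rightarrow$ (P), and no implication can be reversed. Our first result decides when Koike's conclusion holds in a compact surface.

\begin{theorem}\label{thm:compact}
Let $S$ be compact and $\theta$ irrational. Then $(S,C)$ is standard if and only if $\theta$ satisfies {\rm (E)}.
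\end{theorem}

Both directions hold for each individual surface, with no genericity assumption. In particular, the theorem covers every nine-point blow-up considered in \cite{K2} for which $t$ has the above form.

The second result is local. Call $C$ {\it isolated} if some neighborhood of $C$ contains no compact curve disjoint from $C$. For $g=\sum_{m\geq1}g_mw^m\in\C\{w\}$, let $V_t(g)$ be the neighborhood with gluing map $(z,w)\mapsto(zw^ne^{g(w)},tw)$, as in Example \ref{ex:model}.

\begin{theorem}\label{thm:local}
Fix $n\geq1$ and an irrational $\theta$, and consider all germs $(S,C)$ with these data.
\begin{enumerate}
\item Every germ in which $C$ is isolated is standard if and only if {\rm (E)} holds.
\item Every germ in which $C$ is isolated is isomorphic to some $V_t(g)$ if and only if {\rm (P)} holds.
\item The cycle is isolated in each $V_t(g)$. Moreover, $V_t(g)\cong V_t(\widetilde g)$ if and only if, for some $\omega$ with $\omega^n=1$, the series
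\[
\sum_{m\geq1}\frac{g_m-\omega^m\widetilde g_m}{1-t^m}\,w^m
\]
has a positive radius of convergence.
\end{enumerate}
\end{theorem}

Thus, under (E), compact curves accumulating on $C$ are the only obstruction to Koike's conclusion. One would like to classify all germs, isolated or not. The last theorem shows that no reasonable invariants can do this beyond the Brjuno range, even for foliated germs with one fixed holonomy.

\begin{theorem}\label{thm:wild}
If {\rm (B)} holds, every germ $(S,C)$ is standard. If {\rm (B)} fails, put $f(w)=tw+w^2$. Then there is a continuous map $\alpha\mapsto g_\alpha$ from $[0,1]^{\mathbb N}$ to the bounded holomorphic functions on $\{|w|<1/4\}$ such that the germs of Example \ref{ex:model} satisfy
\[
V(f,g_\alpha)\cong V(f,g_\beta)\iff \alpha_j=\beta_j\ \text{for all large }j .
\]
\end{theorem}

The relation on the right is known as $E_1$. By Kechris and Louveau \cite{KL}, it is not Borel reducible to the orbit relation of any Borel action of a Polish group. So for non-Brjuno $\theta$ there are no complete Borel invariants, even modulo such an action.

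The subject begins with Arnol'd's theorem on elliptic curves \cite{A} and with Ueda's theory \cite{U}, which Koike extended to singular curves \cite{K1,K3}. For smooth curves, linearization under Brjuno type conditions is due to Gong--Stolovitch \cite{GS} and S.~Ogawa \cite{O}. Arnol'd proposed that divergence should be explained by nearby compact curves, and Theorem \ref{thm:local} gives the exact range of this principle for cycles. P\'erez-Marco's theory was applied to neighborhoods of torus leaves by Koike and N.~Ogawa \cite{KO}, in a setting where a foliation is given. Filip and Tosatti \cite{FT} found a dense $G_\delta$ set of non-linearizable nine-point blow-ups along a smooth cubic, by approximation with Halphen surfaces. Our proof of necessity in Theorem \ref{thm:compact} makes such an approximation quantitative. Chen, Filip, Sun, Tosatti and Zhang \cite{CFSTZ} used the volume form attached to an anticanonical curve to avoid small divisors. Proposition \ref{prop:sympl} is an instance of that principle.

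Our main tool is a holomorphic germ in one variable that serves as a holonomy, although no foliation near $C$ is given. We let the gluing map act on a Banach space of holomorphic annuli, restrict it to a center manifold, and straighten the result quasiconformally. The straightening follows an idea of Lyubich, Radu and Tanase \cite{LRT} for germs in finite dimension; we prove the version that we need.

Section 2 sets up coordinates and models, and Section 3 constructs the holonomy. Theorems \ref{thm:local} and \ref{thm:wild} are proved in Section 4, and Theorem \ref{thm:compact} in Section 5.

\section{Preliminaries}

In Sections 2 and 3 we assume only $|t|=1$, unless stated otherwise. We write $\Delta_\rho=\{\xi\in\C:|\xi|<\rho\}$.

\subsection{Cutting the cycle}\label{ss:cut}
Let $\cT\supset(\C^*)^2$ be the smooth toric surface with charts $(zw^{-j},w^{j+1}/z)\in\C^2$, $j\in\Z$. Its boundary is an infinite chain of $(-2)$-curves $D_j$, and
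\begin{equation}\label{eq:div}
\operatorname{div}w=\sum D_j,\qquad \operatorname{div}z=\sum jD_j .
\end{equation}

Take the universal covering of a neighborhood of $C$ that deformation retracts onto $C$. The preimage of $C$ is also a chain of $(-2)$-curves, which we again call $D_j$. The deck group has a generator $F$ with $F(D_j)=D_{j+n}$. Put $D=D_1\cup\dots\cup D_n$ and $o_j=D_j\cap D_{j+1}$.

The curve $D$ contracts to a rational singularity \cite[III.3]{BHPV}. So $H^1(\cO)=0$ for the germ along $D$, and a line bundle of degree zero on $D_1,\dots,D_n$ is trivial near $D$. Hence there are holomorphic functions $z,w$ near $D$ with the divisors \eqref{eq:div}. For any such pair, $zw^{-j}$ has degree one on $D_j$ for $1\leq j\leq n$. So $(z,w)$ identifies a neighborhood of $D$ with a neighborhood of $D$ in $\cT$. Comparing divisors near $o_0$, we get
\begin{equation}\label{eq:F}
z\circ F=zw^ne^{a},\qquad w\circ F=twe^{b},
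\end{equation}
with $a,b$ holomorphic and $b(o_0)=0$. This fixes our orientation convention for $t$. By rescaling $w$, we arrange that $a(o_0)=0$.

Put $\zeta=w^{n+1}/z$. Following \cite{K2}, we use
\[
x=z,\qquad y=\zeta\circ F
\]
as coordinates at $o_0$. There $w/xy$ is a unit, and $\zeta$ and $z\circ F$ are divisible by $w$. If we multiply $w$ by $\exp(b(z,0)-b(0,\zeta))$, the new $b$ vanishes on both axes. So we may, and do, assume that {\it $b$ is divisible by $w$}.

The germ $(S,C)$ is recovered by gluing neighborhoods of $o_0$ and $o_n$ by $F$. By an {\it isomorphism} we mean a biholomorphism of germs that preserves each component, each node and the orientation of the cycle. Equivalently, it is an automorphism of the germ $(\cT,D)$ that preserves each $D_j$ and conjugates the gluing maps.

\subsection{The models}

\begin{example}\label{ex:model}
For holomorphic germs $f(w)=tw+O(w^2)$ and $g(w)=O(w)$, let $V(f,g)$ be the germ with gluing map
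\[
F(z,w)=(zw^ne^{g(w)},f(w)).
\]
If $f(w)=tw$, we write $V_t(g)$. This germ is represented by the {\it tubes} $\{|w|<\rho\}/\langle F\rangle$, where $\{|w|<\rho\}\subset\cT$. The germ $V_t(0)$ is the standard model of \cite{K2}.
\end{example}

\begin{lemma}\label{lem:iso}
Suppose that $t$ is not a root of unity. The isomorphisms $V(f,g)\to V(\widetilde f,\widetilde g)$ are exactly the maps $(z,w)\mapsto(ze^{k(w)},\phi(w))$, where $k,\phi$ are holomorphic germs, $\phi(0)=0\neq\phi'(0)$, and
\begin{equation}\label{eq:iso}
\phi\circ f=\widetilde f\circ\phi,\qquad
\phi(w)^ne^{\widetilde g(\phi(w))+k(w)}=w^ne^{g(w)+k(f(w))}.
\end{equation}
\end{lemma}

\begin{proof}
We first prove the following claim.
\begin{itemize}
\item[$(*)$] If $\psi$ is holomorphic near $D$, vanishes on $D$, and satisfies $\psi\circ F=(1+O(w))\psi$ near $o_0$, then $\psi=0$.
\end{itemize}
Otherwise write $\psi=w^l\psi_1$, with $\psi_1$ not divisible by $w$. Then $t^l\psi_1\circ F=\psi_1$ on $\{w=0\}$ near $o_0$. The function $\psi_1$ is a constant $c$ on $D$. If $c=0$, this relation makes $\psi_1$ vanish also on $D_0$ and $D_{n+1}$, so $w$ divides $\psi_1$. Hence $c\neq0$. Then $t^l=1$, so $l=0$, which contradicts $\psi|_D=0$.

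Let $\Phi$ be an isomorphism. The field $z\partial_z$ is invariant under both gluing maps. So $\Phi^*(z\partial_z)=v_1z\partial_z+v_2w\partial_w$ is $F$-invariant, with $v_1,v_2$ holomorphic near $D$. Invariance means that
\[
v_2\circ F=\frac{wf'(w)}{f(w)}\,v_2,\qquad v_1\circ F=v_1+(n+wg'(w))v_2 .
\]
Since $\Phi$ multiplies $z$ and $w$ by units, $(v_1,v_2)=(1,0)$ at $o_0$, and hence on $D$. By $(*)$ we get $v_2=0$, and then $v_1=1$. Thus $z\partial_z$ annihilates $w\circ\Phi$ and $(z\circ\Phi)/z$, so these are functions of $w$. Finally, \eqref{eq:iso} says exactly that $\Phi$ conjugates the gluing maps.
\end{proof}

\begin{remark}
By the lemma, the automorphism group of $V_t(0)$ is one-dimensional, whereas ${\rm Aut}^0(C)=(\C^*)^n$. So the restriction of an isomorphism to $C$ can be prescribed when $n=1$, but not when $n\geq2$. In the latter case, \cite[Theorem 1.1]{K2} should be read up to an automorphism of $C$.
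\end{remark}

\subsection{A splitting at the node}\label{ss:split}
For small $r>0$, put
\[
W=\{|z|<r,\ |\zeta|<r\},\qquad U=\{|x|<r,\ |y|<r\}.
\]
The sets $W$ form a basis of neighborhoods of $D$, because $(z,\zeta,w)$ is the contraction of $D$ onto $\{z\zeta=w^{n+1}\}$.

Let $\cB$ be the Banach algebra of series $\sum c_{ij}x^iy^j$ with finite norm $\sum|c_{ij}|r^{i+j}$. Let $\cP$ be the analogous space of series in one variable without constant term. Take $r$ so small that $a$, $b/w$, $(w/xy)^{\pm1}$, $\zeta/w$ and $(z\circ F)/w$ lie in $\cB$, and that $\|\zeta\|,\|z\circ F\|\leq r/2$. Then $U\cup F(U)\subset W$. The operators
\[
A_+p=p(z\circ F)/w,\qquad A_-q=q(\zeta)/w
\]
from $\cP$ to $\cB$ are bounded. The map
\[
\Lambda\colon\C\times\cP\times\cP\times\cB\to\cB,\qquad
\Lambda(\gamma,p,q,M)=\gamma-p(x)+q(y)+wM,
\]
is an isomorphism.

\begin{lemma}\label{lem:horiz}
Suppose that $w\circ F=tw$. Then there are holomorphic functions $g$ on $\Delta_\rho$ and $k$ on $W\cap\{|w|<\rho\}$, both $O(\|a\|)$, such that $(ze^k,w)$ identifies $(S,C)$ with $V_t(g)$. The radius $\rho$ and the implied constant depend only on bounds for $\|\Lambda^{-1}\|$ and $\|A_\pm\|$.
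\end{lemma}

\begin{proof}
We look for a bounded holomorphic map $c\mapsto(g(c),p_c,q_c,M_c)$ on $\Delta_\rho$ such that
\[
\Lambda(-g(c),p_c,q_{tc},M_c)+c\,(A_+p_{tc}-A_-q_c-M_c)=-a .
\]
Since $|t|=1$, the first term is an isomorphism for the supremum norms. The second has norm $O(\rho)$. So for small $\rho$ there is a solution of size $O(\|a\|)$.

Put $k=p_w(z)+q_w(\zeta)$. Evaluating the equation at points where $w=c$ gives $k\circ F-k=g(w)-a$. Hence $(ze^k)\circ F=ze^kw^ne^{g(w)}$, and $g(0)=a(o_0)=0$.
\end{proof}

\section{Construction of a holonomy germ}

A germ fixing $0$ has {\it small cycles} if every neighborhood of $0$ contains a whole periodic orbit other than $\{0\}$. In this section we prove two propositions.

\begin{proposition}\label{prop:hol}
For every germ $(S,C)$ with $|t|=1$, there is a holomorphic germ $f(\xi)=t\xi+O(\xi^2)$ with the following properties.
\begin{enumerate}
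\item If $f$ is linearizable, then $(S,C)\cong V_t(g)$ for some $g$.
\item If $f$ has small cycles, then $C$ is not isolated.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{prop:sympl}
If $|t|=1$ and $K_S+C$ is trivial near $C$, then $(S,C)\cong V_t(g)$ for some $g$.
\end{proposition}

\subsection{Proof of Proposition \ref{prop:hol}}

\subsubsection{Step 1: The action of $F$ on annuli}
For $c\in\C$ and $p,q\in\cP$, put
\[
\Gamma(c,p,q)=\{w=c\,e^{p(z)+q(\zeta)}\}\subset W .
\]
Given $(c,p',q)$, consider the following equation in $\cB$ for $(\gamma,p,q',M)$. Here primes are labels, not derivatives.
\begin{equation}\label{eq:match}
\Lambda(\gamma,p,q',M)+w(A_+p'-A_-q)-b-cMe^{p(x)+q(\zeta)}=0 .
\end{equation}
For $c=0$, its unique solution is $(0,0,0,b/w-A_+p'+A_-q)$. By the implicit function theorem, there is $\eta\in(0,1/2)$ such that \eqref{eq:match} has a bounded holomorphic solution for $|c|,\|p'\|,\|q\|<2\eta$. Its first three components $\gamma,P_+,P_-$ vanish for $c=0$.

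Write $(c,p,q)\to(c',p',q')$ if
\[
c'=tc\,e^{\gamma(c,p',q)},\qquad p=P_+(c,p',q),\qquad q'=P_-(c,p',q).
\]
In that case, on $\Gamma(c,p,q)\cap U$, equation \eqref{eq:match} reads
\[
p(x)+q(\zeta)+b=\gamma+p'(z\circ F)+q'(\zeta\circ F).
\]
Together with \eqref{eq:F}, this gives
\begin{equation}\label{eq:incl}
F(\Gamma(c,p,q)\cap U)\subset\Gamma(c',p',q').
\end{equation}

Let $c\neq0$ be small and $\|p\|,\|q\|\leq\eta$. Over $|c|^{n+3/4}<|z|<|c|^{1/4}$, the curve $\Gamma(c,p,q)$ is a holomorphic graph
\begin{equation}\label{eq:graph}
w=c\,e^{v(z)},\qquad v=O(|c|^{1/4}).
\end{equation}
Indeed, $v\mapsto p(z)+q(c^{n+1}e^{(n+1)v}/z)$ is a contraction of $\{|v|\leq1\}$, and its values have this size. Let $\ell=\ell(c,p,q)\subset U$ be the loop in this graph over $|z|=|c|^{1/2}$.

Suppose that $(c,p,q)\to(c',p',q')$. Along $F(\ell)$, the function $z$ winds once and has modulus comparable to $|c|^{n+1/2}$. So $F(\ell)$ and $\ell'=\ell(c',p',q')$ are the inner and outer boundaries of an annulus $\Sigma'\subset\Gamma(c',p',q')$.

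\subsubsection{Step 2: A center manifold}
Let $\chi(\xi)=\min\{1,\max\{0,2-|\xi|\}\}$. For small $\delta>0$, define
\[
G=(G_0,G_1,G_2)(\xi,p',q)=\chi(\xi)\,\bigl(t\xi(e^\gamma-1),\,P_+,\,P_-\bigr),
\]
where $\gamma,P_\pm$ are evaluated at $(\delta\xi,p',q)$. This map is defined for $\xi\in\C$ and $\|p'\|,\|q\|\leq\eta$. It is holomorphic for $|\xi|<1$ and vanishes for $\xi=0$. We use maximum norms on products. By Cauchy's estimates, the supremum and the Lipschitz constant of $G$ are $O(\delta)$. Fix $\delta$ so that both are at most some $\ve<\min\{\eta,1/20\}$.

Consider the system, indexed by $j\in\Z$,
\begin{equation}\label{eq:system}
\xi_{j+1}=t\xi_j+G_0(\sigma_j),\quad p_j=G_1(\sigma_j),\quad q_{j+1}=G_2(\sigma_j),
\end{equation}
where $\sigma_j=(\xi_j,p_{j+1},q_j)$. When $|\xi_j|<1$, the $j$-th equations say that $(\delta\xi_j,p_j,q_j)\to(\delta\xi_{j+1},p_{j+1},q_{j+1})$.

Prescribe $\xi_0=\xi$, and rewrite the first equation as
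\[
\xi_j=t^j\xi+\sum_{0\leq i<j}t^{j-1-i}G_0(\sigma_i)-\sum_{j\leq i<0}t^{j-1-i}G_0(\sigma_i).
\]
Then \eqref{eq:system} is a fixed point problem for sequences with $\|p_j\|,\|q_j\|\leq\eta$. For the norm $\sup_j2^{-|j|}\|(\xi_j,p_j,q_j)\|$, it is a contraction with constant $4\ve$. So it has a unique solution, and this solution is $2$-Lipschitz in $\xi$.

Put $h(\xi)=\xi_1$, $\bp(\xi)=p_0$ and $\bq(\xi)=q_0$. The maps $h-t\,\id$, $\bp$ and $\bq$ are $4\ve$-Lipschitz and vanish at $0$. Thus $h$ is an orientation-preserving homeomorphism of $\C$, and $h^{\pm1}$ are $2$-Lipschitz. Also $h(\xi)=t\xi+O(|\xi|^2)$. By uniqueness, $\xi_j=h^j(\xi)$, $p_j=\bp(\xi_j)$ and $q_j=\bq(\xi_j)$. Hence, with $\sigma=(\id,\bp\circ h,\bq)$,
\begin{equation}\label{eq:func}
h=t\,\id+G_0\circ\sigma,\qquad \bp=G_1\circ\sigma,\qquad \bq\circ h=G_2\circ\sigma .
\end{equation}

\subsubsection{Step 3: Estimate of the failure of holomorphy}
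For a Lipschitz map $\phi$ from $\C$ to a complex Banach space, put
\[
[\phi](\xi)=\lim_{\rho\to0}\operatorname{diam}
\Bigl\{\frac{\phi(\xi')-\phi(\xi)}{\xi'-\xi}:0<|\xi'-\xi|<\rho\Bigr\}.
\]
This vanishes exactly when $\phi$ is complex differentiable at $\xi$. A difference quotient of a composition is a product of difference quotients. With the Lipschitz bounds above, this gives
\[
[\bp\circ h]\leq2[\bp]\circ h+[h],\qquad [\bq]\circ h\leq2[\bq\circ h]+[h].
\]
On $\Delta_1$, the derivative of $G$ is complex linear and has norm at most $\ve$. So \eqref{eq:func} shows that $[h]$, $[\bp]$ and $[\bq\circ h]$ are at most $\ve[\sigma]$ there.

Put $\omega=\max\{[\bp],[\bq]\}$, a bounded function. On $\Delta_1$ we get $[\sigma]\leq2\max\{\omega,\omega\circ h\}+\ve[\sigma]$, and therefore
\[
\max\{[h],\,[\bp],\,[\bq]\circ h\}\leq3\ve[\sigma]\leq\tfrac12\max\{\omega,\omega\circ h\}.
\]

Let $T(\xi)=\inf\{|j|:h^j(\xi)\notin\Delta_1\}\in[0,\infty]$. If $T(\xi)\geq2$, the last inequality at $\xi$ and at $h^{-1}(\xi)$ gives $\omega(\xi)\leq\frac12\max_{|j|\leq1}\omega(h^j(\xi))$. Since $T\circ h^{\pm1}\geq T-1$, induction yields
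\begin{equation}\label{eq:decay}
[h],\ [\bp],\ [\bq]=O(2^{-T}).
\end{equation}
Moreover $2^{-T(\xi)}\leq|\xi|$, because $|h^j(\xi)|\leq2^{|j|}|\xi|$.

\subsubsection{Step 4: Straightening}
Almost every $\xi\in\Delta_1$ has an orbit along which $h$ is real differentiable. For such $\xi$, let $\mu_j(\xi)$ be the Beltrami coefficient of $h^j$ at $\xi$. Let $j_-<0<j_+$ be the first backward and forward times at which the orbit leaves $\Delta_1$; they may be infinite.

The hyperbolic distance between $\mu_j(\xi)$ and $\mu_{j+1}(\xi)$ is the logarithm of the dilatation of $h$ at $h^j(\xi)$. At this point $[h]=2|\bar\partial h|$. So by \eqref{eq:decay} the distance is
\[
O\bigl(2^{-\min\{j-j_-,\,j_+-j\}}\bigr)\qquad(j_-<j<j_+).
\]
Define $\mu(\xi)$ as follows.
\begin{itemize}
\item If both $j_\pm$ are finite, take $\mu_j(\xi)$ with $j=\lfloor(j_-+j_+)/2\rfloor$.
\item If only $j_+$ is infinite, take $\lim_{j\to+\infty}\mu_j(\xi)$. If only $j_-$ is infinite, take $\lim_{j\to-\infty}\mu_j(\xi)$.
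\item If both are infinite, all $\mu_j(\xi)$ vanish, and we take $0$.
\end{itemize}
Summing a geometric series shows that the limits exist, and that $\mu(\xi)$ is at hyperbolic distance $O(2^{-T(\xi)})$ from $0$. Extend $\mu$ by zero outside $\Delta_1$. Then $\mu$ is measurable, $\|\mu\|_\infty<1$ and $\mu(\xi)=O(|\xi|)$. Replacing $\xi$ by $h(\xi)$ lowers $j_\pm$ by one, so $h^*\mu=\mu$ almost everywhere on $\Delta_1\cap h^{-1}(\Delta_1)$.

Let $\psi$ be a quasiconformal homeomorphism of $\C$ with Beltrami coefficient $\mu$ and $\psi(0)=0$. Then $f=\psi\circ h\circ\psi^{-1}$ is holomorphic near $0$. Since $|\mu|/|\xi|^2$ is integrable, the Teichm\"uller--Wittich--Belinskii theorem \cite[V.6]{LV} shows that $\psi(\xi)/\xi$ has a finite non-zero limit at $0$. Hence $f'(0)=t$.

\subsubsection{Step 5: The two properties}
If $f$ is linearizable, there is $\rho>0$ such that
\begin{equation}\label{eq:stable}
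h^j(\Delta_\rho)\subset\Delta_1\qquad\text{for all }j\in\Z .
\end{equation}
We show that \eqref{eq:stable} implies $(S,C)\cong V_t(g)$.

By \eqref{eq:decay}, the maps $h,\bp,\bq$ are holomorphic on $\bigcup_jh^j(\Delta_\rho)$. By Montel's theorem, the averages $\frac1m\sum_{j=0}^{m-1}t^{-j}h^j$ have a subsequential limit $\lambda$ on $\Delta_\rho$. It satisfies $\lambda(0)=0$, $\lambda'(0)=1$, and $\lambda\circ h=t\lambda$ near $0$.

At each point of $W$ with $|w|<\delta\rho/6$, Rouch\'e's theorem shows that
\begin{equation}\label{eq:xi}
w=\delta\xi\exp\bigl(\bp(\xi)(z)+\bq(\xi)(\zeta)\bigr)
\end{equation}
has exactly one solution $\xi\in\Delta_{\rho/2}$. This solution is a holomorphic function, equal to $w$ times a unit. By \eqref{eq:incl}, $\xi\circ F=h(\xi)$ near $o_0$. So $\widetilde w=\delta\lambda(\xi)$ satisfies $\widetilde w\circ F=t\widetilde w$, and $\widetilde w/w=1$ on $D$. Lemma \ref{lem:horiz}, applied to $(z,\widetilde w)$, proves (1).

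For (2), let $(\xi_j)$ be a non-zero periodic orbit of $h$ close to $0$. Step 1 gives periodic sequences of loops $\ell_j$ and annuli $\Sigma_j$, where $\Sigma_j$ has outer boundary $\ell_j$ and inner boundary $F(\ell_{j-1})$. The map $F$ is holomorphic and preserves the winding number of $z$ along $\ell_j$. So it takes the inner side of $\ell_j$ to the inner side of $F(\ell_j)$. The annuli of one period therefore glue to a complex torus, which is immersed in $S\setminus C$. On it $|w|=O(\max_j|\xi_j|)$, so these tori enter every neighborhood of $C$. \qed

\subsection{Proof of Proposition \ref{prop:sympl}}
We obtain \eqref{eq:stable} from an action integral. By assumption, there is an $F$-invariant form
\[
\Omega=\kappa\,\Omega_0,\qquad \Omega_0=\frac{dw}{w}\wedge\frac{dz}{z},
\]
where $\kappa$ is a unit near $\overline W$ (after shrinking $r$) and $\kappa|_D=1$. Put
\[
\kappa_1=\int_0^1\bigl(\kappa(\tau^{n+1}z,\tau^2w)-1\bigr)\frac{d\tau}{\tau},\qquad
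\beta=\kappa_1\Bigl(2\frac{dz}{z}-(n+1)\frac{dw}{w}\Bigr).
\]
The integral converges on $W$ and vanishes on $D$, because $\kappa-1=O(|z|+|\zeta|+|w|)$. For $Y=(n+1)z\partial_z+2w\partial_w$, we have $Y\kappa_1=\kappa-1$ and $\beta=\iota_Y(\kappa_1\Omega_0)$. Hence $d\beta=\Omega-\Omega_0$.

Consider loops $\ell$ in $W\setminus\{w=0\}$ along which $z$ has winding number one and $w$ has winding number zero. Define
\[
I(\ell)=\exp\Bigl(\frac1{2\pi i}\int_\ell\bigl(\log w\,\frac{dz}{z}+\beta\bigr)\Bigr).
\]
This does not depend on the branch of $\log w$. By Stokes' theorem, along a homotopy, $2\pi i\log I$ changes by the integral of $\Omega$. Any two such loops in $U\setminus\{xy=0\}$ are homotopic there, and $F^*\Omega=\Omega$. So $I(F(\ell))/I(\ell)$ is the same constant for all of them.

For the loops of Step 1, we have $I(F(\ell))=I(\ell')$, since $\Omega$ vanishes on the curve $\Sigma'$. By \eqref{eq:graph} and Cauchy's estimate for $zv'(z)$, we also have $I(\ell(c,p,q))=c(1+o(1))$ as $c\to0$, uniformly in $p$ and $q$. Since $c'/c\to t$, the constant is $t$. Thus $|I(\ell')|=|I(\ell)|$.

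Choose $\delta$ so small that $1/2\leq|I(\ell(c,p,q))/c|\leq2$ for $0<|c|<2\delta$. As long as an orbit of $h$ stays in $\Delta_1$, forward or backward, we get $|\xi_j|\leq4|\xi_0|$. Since $h^{\pm1}$ are $2$-Lipschitz, induction gives \eqref{eq:stable} with $\rho=1/8$. Step 5 completes the proof. \qed

\section{Proofs of Theorems \ref{thm:local} and \ref{thm:wild}}

We use the following results on holomorphic germs with multiplier $t=e^{2\pi i\theta}$, where $\theta$ is irrational. They are surveyed in \cite[\S 11]{M}.
\begin{itemize}
\item Under (B), every germ is linearizable (Brjuno). If (B) fails, then $tw+w^2$ has small cycles (Yoccoz \cite{Y}).
\item Under (P), every non-linearizable germ has small cycles. If (P) fails, there is a non-linearizable germ without small cycles (P\'erez-Marco \cite{PM}).
\end{itemize}

\subsection{Proof of Theorem \ref{thm:local}}
We begin with (3). Let $Z$ be an irreducible compact curve in a tube of $V_t(g)$, disjoint from $C$. The pluriharmonic function $\log|w|$ is constant on $Z$, so $w$ is locally constant on $Z$. Then the preimage of $Z$ in $\cT$ contains all the curves $\{w=t^jc\}$ for some $c\neq0$. This is impossible, since their union is dense in a real hypersurface. So $C$ is isolated.

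For $f(w)=\widetilde f(w)=tw$, the equations \eqref{eq:iso} say that $\phi(w)=\omega w$ with $\omega^n=1$, and that $k(w)-k(tw)=g(w)-\widetilde g(\omega w)$. This proves (3).

If (P) holds and $C$ is isolated, the germ $f$ of Proposition \ref{prop:hol} has no small cycles. So it is linearizable, and $(S,C)\cong V_t(g)$. By (3), every $V_t(g)$ is standard under (E), while $V_t(w/(1-w))$ is not standard if (E) fails. This proves (1) and the ``if'' part of (2).

If (P) fails, take a non-linearizable $f$ without small cycles. By Lemma \ref{lem:iso}, no $V(f,g)$ is isomorphic to any $V_t(\widetilde g)$. So the next lemma finishes the proof. \qed

\begin{lemma}
If $f$ has no small cycles and $g=n\log(f(w)/tw)$, then $C$ is isolated in $V(f,g)$.
\end{lemma}

\begin{proof}
Near $C$, the complement of $C$ is obtained from $\{|w|^n\leq|z|\leq1,\ w\neq0\}$ by gluing $\{|z|=1\}$ to $\{|z|=|w|^n\}$ by $F$. Suppose that it contains an irreducible compact curve $Z$ very close to $C$. If $w$ is locally constant on $Z$, its values form a non-zero periodic orbit of $f$ near $0$, which is excluded. So $w$ has finite fibers on the part of $Z$ in this fundamental domain.

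For $0\leq\tau\leq1$, the hypersurface $\{|z|=|w|^{n\tau}\}\subset(\C^*)^2$ contains no compact curve. It therefore cuts $Z$ in a piecewise analytic $1$-cycle, which we orient as the boundary of the side $|z|<|w|^{n\tau}$. Let $\nu_\tau(c)$ be the winding number about $c$ of the image of this cycle under $w$. This function is locally constant off a compact null set, and it vanishes outside a small disc.

For $\tau<\tau'$, the argument principle shows that $\nu_\tau(c)-\nu_{\tau'}(c)$ counts the points of $Z\cap\{w=c\}$ between the two hypersurfaces. Hence $\nu_0\geq\nu_\tau\geq\nu_1$ and $\nu_0\not\equiv\nu_1$. The gluing gives $\nu_1\circ f=\nu_0$. In particular, $\nu_0\not\equiv0$.

Suppose that $\nu_0$ takes a positive value. Let $K$ be the closure of $\{\nu_0>0\}$, so that $f(K)$ is the closure of $\{\nu_1>0\}$. Let $c\in f(K)$. Since $w$ has finite fibers, some $\nu_\tau$ is defined and constant near $c$. This constant is positive, as $\nu_\tau\geq\nu_1$. Then $\nu_0>0$ almost everywhere near $c$. Thus $f(K)\subset\operatorname{int}K$.

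Only finitely many components of $\operatorname{int}K$ meet $f(K)$. So some iterate of $f$ maps one of them to a relatively compact subset of itself. By the Schwarz lemma, $f$ has an attracting cycle in $K$. This cycle is not $\{0\}$, since $|t|=1$, and we have a contradiction.

If $\nu_0$ takes a negative value, the same argument applies to $f^{-1}$ and the closure of $\{\nu_1<0\}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:wild}}
Under (B), Proposition \ref{prop:hol} gives $(S,C)\cong V_t(g)$. This germ is standard, because (B) implies (E).

Suppose that (B) fails. Choose cycles $O_j\subset\Delta_{1/4}\setminus\{0\}$ of $f(w)=tw+w^2$ that tend to $0$ and have distinct periods $d_j$. A quadratic polynomial has at most one non-repelling cycle in $\C$ (Douady; see \cite[VI.1]{CG}). So their multipliers satisfy $|\lambda_j|>1$. On $\Delta_{1/4}$, put
\[
R_j(w)=\prod_{c\in O_j}(w-c),\qquad \varphi_j(w)=\sum_{c\in O_j}\log\Bigl(1+\frac{w}{t+c}\Bigr).
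\]
Then $|\varphi_j|\leq d_j$. The identity $f(w)-f(c)=(w-c)(t+w+c)$ gives $R_j\circ f=R_j\prod_c(t+w+c)$. At $w=0$, this shows that $\prod_c(t+c)=1$. Hence $e^{\varphi_j}=(R_j\circ f)/R_j$, with two consequences.

First, $\varphi_j=k_j\circ f-k_j$ near $0$, where $k_j=\log(R_j/R_j(0))$. Second, for a cycle $O\subset\Delta_{1/4}$, the sum $\sum_{O}\operatorname{Re}\varphi_j$ equals $\log|\lambda_j|$ if $O=O_j$, and $0$ otherwise.

Put $g_\alpha=\sum_j\alpha_j\ve_j\varphi_j$, with $0<\ve_j\leq2^{-j}/d_j$. For non-zero cycles $O\subset\Delta_{1/4}$, put
\[
L_\alpha(O)=\sum_{c\in O}\bigl(n\log|c|+\operatorname{Re}g_\alpha(c)\bigr).
\]
Then $L_\alpha(O_j)=L_0(O_j)+\alpha_j\ve_j\log|\lambda_j|$, and $L_\alpha=L_0$ on the other cycles of period $d_j$. There are finitely many of these. We take $\ve_j$ so small that $\ve_j\log|\lambda_j|$ is less than every non-zero value of $|L_0(O)-L_0(O_j)|$ among them.

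If $\alpha_j=\beta_j$ for large $j$, then $g_\beta-g_\alpha=k\circ f-k$ for a finite linear combination $k$ of the $k_j$. So the germs are isomorphic.

Conversely, let $(\phi,k)$ be an isomorphism as in Lemma \ref{lem:iso}. For large $j$, the sets $\phi^{\pm1}(O_j)$ are cycles of period $d_j$. By \eqref{eq:iso}, $L_\beta(\phi(O))=L_\alpha(O)$ for all non-zero cycles $O$ near $0$. If $\phi(O_j)=O_j$, this gives $\alpha_j=\beta_j$. Otherwise it gives
\[
L_0(\phi(O_j))-L_0(O_j)=\alpha_j\ve_j\log|\lambda_j|,
\]
so $\alpha_j=0$ by the choice of $\ve_j$. The same argument for $\phi^{-1}$ gives $\beta_j=0$. \qed

\section{Proof of Theorem \ref{thm:compact}}

Throughout this section, $S$ is compact and $\theta$ is irrational. We refer to \cite{BHPV} for the classification of surfaces and for elliptic fibrations.

\subsection{Sufficiency of (E)}

\begin{lemma}\label{lem:rational}
The surface $S$ is rational. After successively contracting $(-1)$-curves disjoint from $C$, we have $K_S+C\sim0$.
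\end{lemma}

\begin{proof}
The dualizing sheaf of $C$ is trivial, so $K_S|_C=N^{-1}$. A divisor in $|lK_S|$, $l\geq1$, has degree zero on each component of $C$. It is therefore of the form $kC+Z$, with $k\geq0$ and $Z$ disjoint from $C$. This would make $N^{k+l}$ trivial. So $S$ has Kodaira dimension $-\infty$.

Suppose that $S$ is of class VII. Then $b_1=1$, the intersection form is negative definite, and $H^1(S,\C)\to H^1(S,\cO)$ is onto. Since $C^2=0$, the bundle $[C]$ comes from a character of $H_1(S,\Z)$. Its value $t^{\pm1}$ on the loop of $C$ has modulus one and infinite order. As $b_1=1$, the character is unitary. The logarithm of the norm of the canonical section of $[C]$ is then plurisubharmonic and non-constant, which is impossible.

Nor is $S$ birationally ruled over a curve of positive genus. Indeed, $C$ would lie in a fiber, and the fibers are trees of smooth rational curves. Thus $S$ is rational.

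Since $H^1(S,K_S)=0$, a nowhere vanishing section of $(K_S+C)|_C$ extends to $S$. Its divisor $Z$ is disjoint from $C$. Suppose that $Z\neq0$. Then $Z$ is not numerically proportional to $C$, since otherwise $N$ would be torsion. By the Hodge index theorem, $Z^2<0$. So some component $E$ of $Z$ has $K_S\cdot E=Z\cdot E<0$ and $E^2<0$. It is a $(-1)$-curve disjoint from $C$. Contract it and repeat.
\end{proof}

By this lemma and Proposition \ref{prop:sympl}, $(S,C)\cong V_t(g)$ for some $g$. Under (E), this germ is standard by Theorem \ref{thm:local}\,(3).

\subsection{Approximation by surfaces with torsion normal bundle}
From now on, we assume that $(S,C)$ is standard and that $K_S+C\sim0$. Put $t_s=te^s$. Implied constants may depend on $(S,C)$, but not on $s$ or $m$.

\begin{lemma}\label{lem:approx}
There are $\rho,\ve_0\in(0,1)$ with the following property. Suppose that $t_s$ is a primitive $m$-th root of unity and $m^2|s|<\ve_0$. Then there are a rational surface $S_s$, a cycle $C_s\subset S_s$, and a $2$-form $\Omega_s$ with divisor $-C_s$, such that a neighborhood of $C_s$ is the tube $|w|<\rho$ of some $V_{t_s}(g)$. On this tube,
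\[
g=O(m|s|),\qquad \Omega_s=\kappa\,\Omega_0,\qquad \kappa=1+O(m|s|),\qquad \kappa|_{C_s}=1 .
\]
\end{lemma}

\begin{proof}
Since $K_S^2=0$, there is a $(-1)$-curve in $S$. It is not a component of $C$, and it meets $C$ transversally at one smooth point. Contract it, and blow up a moving point of the image of $C$. This gives a holomorphic family $(S_s,C_s,\Omega_s)$ with $C_s\cong C$. Multiplying the $\C^*$-coordinate of the point by a constant multiplies the monodromy of the normal bundle by that constant or by its inverse. So we can choose the parameter so that the monodromy is $t_s$.

Next we extend the standard coordinates $z,w$ of $S_0$ to the family. They are trivializations, for $s=0$, of two line bundles $\mathcal L$ defined near $D$ in the covering of the total space. By \cite{R}, a family of manifolds whose central fiber contains an exceptional set $D$ admits a simultaneous contraction near $D$. Thus there is a proper map $\pi$ from a neighborhood of $D$ in the total space, having $D$ as a fiber. The stalk of $R^1\pi_*\mathcal L$ at $\pi(D)$ is finitely generated. Multiplication by $s$ is onto on this stalk, because $H^1(\cO)=0$ for the germ along $D$ in the central fiber. By Nakayama's lemma the stalk vanishes, so $z$ and $w$ extend.

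The normalizations of \S\ref{ss:cut}, and the normalization $\kappa|_D=1$, are holomorphic in $s$. For $s=0$ we have $a=b=0$, and $\kappa=1$ by $(*)$. So $a$, $b$ and $\kappa-1$ are $O(|s|)$ on fixed neighborhoods. All constructions of \S\ref{ss:split} and Section 3 can therefore be made with the same $r,\eta,\delta$ for all small purely imaginary $s$. In particular, \eqref{eq:stable} holds on $\Delta_{1/8}$.

The solution of \eqref{eq:match} is holomorphic in $s$, and it vanishes when $s=0$ and $p'=q=0$. Hence $G(\xi,0,0)=O(|s|)$. Since $G$ is $\ve$-Lipschitz, \eqref{eq:func} shows that $\bp$, $\bq$ and $h-t_s\id$ are uniformly $O(|s|)$. It follows that $h^j=t_s^j\id+O(j|s|)$ for $j\geq0$.

By Step 5, $h$ is linearizable, so $h^m=\id$ on $\Delta_{1/8}$. Hence
\[
\lambda=\frac1m\sum_{j=0}^{m-1}t_s^{-j}h^j=\id+O(m|s|).
\]
By \eqref{eq:xi} and the Schwarz lemma, $\widetilde w/w=1+O(m|s|)$ on a fixed neighborhood of $D$. For small $\ve_0$, the pair $(z,\widetilde w)$ therefore gives coordinates on a fixed neighborhood of $D$, and the new $a$ is $O(m|s|)$. Lemma \ref{lem:horiz} now applies with a fixed smaller $r$ and with uniform constants. It gives $g,k=O(m|s|)$ on fixed neighborhoods. By Cauchy's estimates, the new $\kappa$ is $1+O(m|s|)$. Its value at $o_0$ is unchanged.

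Finally, a small neighborhood of $D$ in the total space meets its translate by $F^j$, $j\neq0$, only for $j=\pm1$, and only near $o_0$ and $o_n$. So a tube of fixed radius embeds in $S_s$.
\end{proof}

\subsection{An algebraic obstruction}
Let $E_4,E_6$ be the Eisenstein series with constant term $1$, evaluated at $Q^n$. Put $\vartheta=Q\,d/dQ$. Consider the equations
\begin{equation}\label{eq:mod}
A(u)H^4=(\vartheta u)^4E_4,\qquad B(u)H^6=(\vartheta u)^6E_6 .
\end{equation}
The unknowns are monic polynomials $A,B$ of degrees $4,6$, and formal series
\[
u=Q^{-1}+\sum_{k\geq1}u_kQ^k,\qquad H=1+\sum_{k\geq1}H_kQ^k .
\]

\begin{lemma}\label{lem:null}
There are polynomials $R_1,\dots,R_d$ in finitely many coefficients of $A,B,u,H$, depending only on $n$, such that every solution of \eqref{eq:mod} satisfies $\sum_{k=1}^dR_kH_k=1$.
\end{lemma}

\begin{proof}
We first show that there is no solution with $H=1$. For such a solution, $J=E_4^3/(E_4^3-E_6^2)$ equals $A(u)^3/(A(u)^3-B(u)^2)$, a non-constant rational function of $u$. The classical identity $\vartheta J=-nJE_6/E_4$ then gives $(\vartheta u)E_4/E_6\in\C(u)$. Also $(\vartheta u)^2E_6/E_4=B(u)/A(u)$. Multiplying, we find $(\vartheta u)^3\in\C(u)$. By \eqref{eq:mod}, both $E_4$ and $E_6$ are then algebraic over $\C(u)$. This contradicts their algebraic independence.

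So the coefficient equations of \eqref{eq:mod}, together with all $H_k$, have no common zero. The Nullstellensatz holds for polynomials in countably many variables over $\C$, because a field extension of $\C$ of countable dimension is trivial. Hence finitely many of these polynomials generate the unit ideal.
\end{proof}

\subsection{Necessity of (E)}
Let $s,m$ be as in Lemma \ref{lem:approx}. The normal bundle $N_s$ of $C_s$ has order $m$, so $N_s^j$ has no cohomology for $0<j<m$. Also $H^1(S_s,\cO)=0$. The sequences
\[
0\to\cO((j-1)C_s)\to\cO(jC_s)\to N_s^j\to0
\]
show that $|mC_s|$ is a pencil without base points. Being complete, it defines a fibration $u\colon S_s\to\mathbb P^1$ with connected fibers. The general fiber has genus one, and we take $u^*(\infty)=mC_s$.

On the tube, put
\[
Q=\prod_{j=0}^{m-1}t_s^jw\,e^{g(t_s^jw)/n}=\pm w^m\exp O(m^2|s|).
\]
This is a holomorphic function of $w^m\in\Delta_{\rho^m}$. For small $\ve_0$, it is univalent on $\Delta_{\rho^m/2}$, and the image of that disc contains $\Delta_R$, where $R=\rho^m/4$.

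Since $F^m(z,w)=(Q^nz,w)$, the non-zero level sets of $w^m$ are the elliptic curves $\C^*/Q^{n\Z}$. They are disjoint from $C_s$ and have self-intersection zero, so they are whole fibers of $u$. Hence $u$ is a univalent meromorphic function of $Q\in\Delta_R$. After an affine change of $u$, we have $u=Q^{-1}+\sum_{k\geq1}u_kQ^k$. The area theorem gives
\begin{equation}\label{eq:uk}
|u_k|\leq R^{-k-1}.
\end{equation}

The function $\kappa$ is constant on the fibers. By Cauchy's estimates,
\begin{equation}\label{eq:Hk}
m\Omega_s=H(Q)\frac{dQ}{Q}\wedge\frac{dz}{z},\qquad H(0)=1,\qquad H_k=O(m^2|s|R^{-k}).
\end{equation}

Write $m\Omega_s=du\wedge\omega_u$. Let $A(u)/12$ and $-B(u)/216$ be the Weierstrass invariants $g_2$ and $g_3$ of the smooth fiber over $u$, equipped with the $1$-form $\omega_u$. We claim that $A$ and $B$ are entire. The canonical bundle is trivial over $u\in\C$. So the fibers there contain no $(-1)$-curves and, by the canonical bundle formula, are not multiple. Locally over $\C$, the fibration thus has a section and a minimal Weierstrass model. In this model, $\omega_u$ is a unit times the usual invariant differential. This proves the claim.

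The curve $\C^*/Q^{n\Z}$ with the form $dz/z$ has invariants $E_4/12$ and $-E_6/216$. On the tube, $\omega_u=(H/\vartheta u)\,dz/z$. So the equations \eqref{eq:mod} hold. Letting $Q\to0$ shows that $A$ and $B$ are monic polynomials of degrees $4$ and $6$. Comparing the non-positive powers of $Q$ expresses their coefficients as universal polynomials in finitely many $u_k$ and $H_k$.

Lemma \ref{lem:null}, together with \eqref{eq:uk} and \eqref{eq:Hk}, now gives $1\leq e^{O(m)}|s|$. Including the trivial case $m^2|s|\geq\ve_0$, we obtain $L>0$ such that
\[
|s|\geq e^{-Lm}\qquad\text{whenever }te^s\text{ is a primitive }m\text{-th root of unity}.
\]

Given $m\geq1$, choose $s$ of least modulus with $(te^s)^m=1$. Then $m|s|\leq\pi$, and $te^s$ has order at most $m$. Hence
\[
|t^m-1|\geq\frac2\pi\,m|s|\geq\frac2\pi\,e^{-Lm}.
\]
This is (E), and Theorem \ref{thm:compact} is proved. \qed

\end{document}
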